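\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\M{\mathcal M}
\def\Hc{\mathcal H}
\def\V{\mathcal V}
\def\W{\mathcal W}
\def\X{\mathcal X}
\def\I{\mathcal I}
\def\T{\mathcal T}
\def\D{\mathcal D}
\def\ga{\mathfrak a}
\def\gl{\mathfrak g}
\def\gt{\mathfrak t}
\def\e{\epsilon}
\def\Id{\mathrm{Id}}

\begin{document}

\title[Geodesic flows with one positive Lyapunov exponent]
{Global rigidity of geodesic flows with one positive Lyapunov exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the geodesic flow of a closed negatively curved manifold of dimension at least three. We prove that if its positive Lyapunov exponents with respect to the Liouville measure are all equal, then the curvature is constant. This was previously known under $1/4$-pinching, and it answers a question of Butler for the Liouville measure. The proof is based on amenable reduction of the derivative cocycle, with smoothness of the flow taking the place of fiber bunching.
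\end{abstract}

\maketitle

\section{Introduction and Statements of Results}

Geodesic flows in negative curvature are the classical examples of Anosov flows, and a recurring question is which of their dynamical invariants detect constant curvature. Let $M$ be a closed connected $C^\infty$ Riemannian manifold of negative sectional curvature, let $g^t$ be its geodesic flow on the unit tangent bundle $SM$, and let $E^u$ be the unstable bundle. If the curvature is constant, then $Dg^t$ is conformal on $E^u$. Conversely, for $\dim M\ge3$ uniform quasiconformality on $E^u$ forces constant curvature \cite{Ka,Y,S,BCG}. Butler showed that it is enough to look at periodic orbits.

\vskip.2cm
\noindent\cite[Theorem 1.1]{B1} {\it Let $\dim M\ge 3$. Suppose that for each periodic orbit the eigenvalues of the return map on $E^u$ have the same modulus. Then $M$ has constant curvature.}
\vskip.2cm

The exponents of a single measure carry much less information than periodic data. Still, for small perturbations of many toral automorphisms the exponents of the volume suffice for smooth rigidity \cite{SY,GKS}. For geodesic flows the following is known under a curvature restriction.

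\vskip.2cm
\noindent\cite[Theorem 1.2]{B1} {\it Let $\dim M\ge3$ and let the curvature be strictly $1/4$-pinched at each point. If $Dg^t|E^u$ has only one Lyapunov exponent for some ergodic measure with full support and local product structure, then $M$ has constant curvature.}
\vskip.2cm

Right after this theorem Butler asks whether the pinching assumption can be dropped. In \cite{B2} he obtained constant curvature without pinching when $Dg^t|E^u$ is measurably irreducible, which leaves open the case of measurable invariant sub-bundles. Our main result answers the question for the Liouville measure in all dimensions.

\begin{theorem}\label{main}
Let $M$ be a closed connected $C^\infty$ Riemannian manifold of negative sectional curvature with $\dim M\ge 3$. The positive Lyapunov exponents of the geodesic flow with respect to the Liouville measure are all equal if and only if $M$ has constant curvature.
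\end{theorem}

\begin{remark}
In particular, for a closed $3$-manifold of non-constant negative curvature the Lyapunov spectrum of the Liouville measure is simple. For surfaces there is only one positive exponent, whatever the metric.
\end{remark}

\begin{remark}
The proof uses absolute continuity of the Liouville measure and its invariance under the flip. We do not treat the other measures allowed in Butler's question.
\end{remark}

\begin{remark}
Katok's entropy conjecture, the subject of the recent preprint \cite{O}, assumes that the Liouville measure has maximal entropy. Our assumption only compares the exponents of this measure with each other, and we do not use \cite{O}.
\end{remark}

We follow the strategy that Gogolev, Kalinin and Sadovskaya used for toral automorphisms in \cite[Section 3.1]{GKS}. A cocycle with one exponent is reduced to an amenable group, the reducible alternatives are excluded, and conformality remains. In \cite{GKS}, as in \cite{B1}, the reduction is continuous by \cite{KS13}. This requires fiber bunching, which is the role of pinching in \cite{B1}. Without bunching, holonomies exist only along almost every leaf, as in \cite{V}, and we have to work with measurable sub-bundles.

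We replace bunching by high smoothness along the leaves. The main new step is an algebraic relation between the non-smooth parts of the stable and unstable bundles (Proposition \ref{product}). These parts are described by templates, a notion due to Tsujii and Zhang \cite{TZ} and developed by Eskin, Potrie and Zhang \cite{EPZ}. The relation leads either to a smooth symplectic splitting or to an isotropic sub-bundle that is integrable to infinite order almost everywhere. We exclude the first by an argument in the style of \cite{BFL}, and the second by a real analogue of Hartogs' lemma on separately holomorphic functions.

\section{Definitions, notations, and outline of the proof of Theorem \ref{main}}

\subsection{Definitions and notations}
We write $\dim M=m+1$, $\M=SM$, $f=g^1$, and $\iota(x)=-x$ for the flip. We denote by $\mu$ the Liouville probability measure and assume from now on that its positive exponents are all equal to $\chi$. Let $X$ be the generator of the flow, $\alpha$ the contact form, $\omega=d\alpha$, and $\Hc=\ker\alpha=E^u\oplus E^s$. The strong foliations are $W^u,W^s$ and the weak ones are $W^{cu},W^{cs}$. We fix $0<\lambda<\kappa$ such that
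$$
\|Dg^{-t}|E^u\|,\ \|Dg^t|E^s\|\le Ce^{-\lambda t},\qquad \|D^kg^{\pm t}\|\le C_ke^{k\kappa t}\qquad(t\ge0).
$$
Each statement below about unstable objects has a stable counterpart, obtained by reversing time.

We identify $E^s$ with the dual of $E^u$ by $\omega$. Thus $E^u$ has a uniformly smooth structure along $W^{cu}$ as a sub-bundle, and one along $W^{cs}$ as the dual of $E^s$, or equivalently as $\Hc/E^s$. A {\it tensor bundle} is a finite sum of bundles $(E^u)^{\otimes i}\otimes(E^s)^{\otimes j}$ with the same $i-j$. It has only one exponent.

\vskip.1cm
{\bf Notation.} Measurable objects are considered mod $0$, and {\it invariant} refers to the flow. A measurable section is {\it leafwise smooth} if on almost every stable leaf and almost every unstable leaf it agrees a.e. with a $C^\infty$ section.
\vskip.1cm

By recurrence, an invariant measurable section of a bundle with no zero exponent vanishes. As the exponents on $\Hc$ are $\pm\chi$, we obtain:
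\begin{equation}\label{odd}
\text{an invariant tensor with three indices in subquotients of $\Hc$ is zero.}
\end{equation}

\subsection{Affine structures}
Let $\varepsilon=\lambda/10$. For large $t_*$ the H\"older function
$$\psi=t_*^{-1}\log\big(\|Dg^{t_*}|E^u\|\,\|(Dg^{t_*}|E^u)^{-1}\|\big)\ge0$$
has $\int\psi\,d\mu<\varepsilon$. For a large constant $C_0$ we set
$$
K^\pm(x)=C_0\,\sup_{t\ge0}\,\exp\Big(\int_0^t\psi(g^{\pm t'}x)\,dt'-\varepsilon t\Big).
$$
By submultiplicativity, $\|A\|\|A^{-1}\|\le CC_0^{-1}K^-(x)e^{\varepsilon t}$ for $A=Dg^{-t}|E^u_x$. Also, $K^-(g^{-t}x)\le e^{\varepsilon t}K^-(x)$ for $t\ge0$, $K^\pm(g^tx)\le e^{C|t|}K^\pm(x)$ for all $t$, and $K^-$ changes by a bounded factor on each unit unstable ball $W^u_1(x)$. The measure of the set where $\int_0^t\psi\circ g^{\pm t'}dt'>\varepsilon t$ decays exponentially in $t$ by the large deviation theorem \cite{Ki}. Hence for some $c>0$,
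\begin{equation}\label{tail}
\mu\{K^\pm>R\}\le CR^{-c}.
\end{equation}

Almost every unstable leaf carries an invariant affine structure \cite{KS17}. That is, there are $C^\infty$ diffeomorphisms $\exp^u_x:E^u_x\to W^u(x)$ with $\exp_x^u(0)=x$, $D_0\exp^u_x=\Id$ and $g^t\circ\exp^u_x=\exp^u_{g^tx}\circ Dg^t$, whose transition maps are affine. We need the following bounds, where $K=K^-(x)$:
\begin{equation}\label{nf}
\|D^k\exp^u_x(u)\|\le C_kK^{k-1},\quad \|(D\exp^u_x(u))^{-1}\|\le2\quad\text{for }|u|\le1/K.
\end{equation}
To see this, write $f^{-1}$ near $f^{-n}x$ in normal coordinates of the leaves as $A_n+q_n$, with $A_n$ linear and $q_n=O(|u|^2)$, and let $A^{(n)}=A_{n-1}\cdots A_0$. The inverse of $\exp^u_x$ is the infinite composition of the maps $\Id+(A^{(n+1)})^{-1}q_n\circ A^{(n)}$. After rescaling by $K$, the $n$th map is $O(C_0^{-1}e^{-\lambda n/2})$-close to the identity in each $C^k$ norm.

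The parallel transport of the affine structure is the {\it holonomy} $H^u_{x,z}:E^u_x\to E^u_z$. It acts on $E^s$ by duality, and hence on all tensor bundles. Applying \eqref{nf} at $f^{-n}x$ with $n\approx C\log(RK)$, $R\ge1$, we get
\begin{equation}\label{hol}
W^u_1(x)\subset\exp^u_x\{|u|\le K^C\},\qquad
\|(H^u_{x,\exp^u_xu})^{\pm1}\|\le(RK)^C\ \text{ for }|u|\le R.
\end{equation}
In the same way, the holonomies are uniformly smooth on $W^u_1(x)$ when $K$ is bounded. By the usual product formula for their densities, the conditional measures of $\mu$ on unstable leaves are Lebesgue measures in affine coordinates.

\subsection{Amenable reduction}
A {\it frame} at $x$ is a linear isomorphism $p:\R^m\to E^u_x$. By duality it extends to a symplectic map from $\E=\R^m\oplus\R^{m*}$ to $\Hc_x$. Let $G\subset GL(m,\R)$ be the algebraic hull of the projectivized cocycle. This is the smallest real algebraic group containing the scalars for which there is an invariant measurable principal $G$-bundle of frames $\pi:\X\to\M$. We write $\gl$ for its Lie algebra and $G^0$ for its identity component.

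By \cite[Section 9.2]{Z}, $G$ is amenable, and each invariant measurable sub-bundle of a tensor bundle is the image of one $G$-invariant subspace under all frames in $\X$. By amenability, $G^0$ preserves a conformal structure on each $\gl$-irreducible subspace of $\R^m$ or $\R^{m*}$ \cite{Mo}. By Chevalley's theorem, $G$ is the stabilizer of a line in a tensor space. This line defines an invariant line field $\ell$ in a tensor bundle, and $\ell$ determines $\X$.

\begin{lemma}\label{IP}
The line field $\ell$ is parallel along almost every stable and unstable leaf. Hence both holonomies preserve $\X$.
\end{lemma}

\begin{proof}
We use Ledrappier's invariance principle \cite[Theorem 1]{Le}. It concerns a log-integrable linear cocycle with one exponent that is measurable with respect to a generating $\sigma$-algebra $\mathcal B$, for which the base map is also measurable. It states that every invariant measure on the projective bundle over the given measure has a $\mathcal B$-measurable disintegration.

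Take an increasing generating partition subordinate to $W^u$ with atoms of diameter at most one \cite{LS}, and trivialize the bundle by holonomy along each atom. The cocycle over $f^{-1}$ becomes constant on atoms, and it remains log-integrable by \eqref{tail} and \eqref{hol}. So $\ell$ is parallel on atoms, and by invariance on leaves.
\end{proof}

\subsection{Templates}
Lagrangian complements to $E^u$ in $\Hc$ form an affine space over $S^2E^u$, the bundle of symmetric maps $E^s\to E^u$. The vertical bundle $\V$ of $SM\to M$ is a smooth such complement. Let $T^t_x(u)\in S^2E^u_x$ be the difference $E^s-g^t_*\V$ at $\exp^u_xu$, moved to $x$ by holonomy, and let $T_x=T^0_x$.

For $0\le t'\le1$ the function $T_x^{t+t'}-T_x^t$ is the image under $g^t$ of a uniformly smooth tensor on $W^u(g^{-t}x)$. By \eqref{nf}, for a.e. $x$ its derivatives of order $k$ on bounded sets are at most $e^{(2\chi-k(\chi-\varepsilon))t+o(t)}$. This decays exponentially for $k\ge3$. Hence, after we subtract the quadratic Taylor polynomial of $T_x^t-T_x$, the functions $T^t_x$ converge as $t\to\infty$ to a continuous function $\bar T_x$, the {\it template}. The difference $\bar T_x-T_x$ is smooth, and
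\begin{equation}\label{equiv}
\bar T_{g^tx}(Dg^tu)=Dg^t\,\bar T_x(u)+\text{a polynomial of degree at most }2.
\end{equation}

Let $\T_x\subset S^2E^u_x$ be the smallest subspace modulo which $\bar T_x$ is a polynomial of degree at most $4$. By \eqref{equiv}, $\T$ is an invariant measurable sub-bundle. So it is given by a $G$-invariant space $\gt$ of symmetric maps $\R^{m*}\to\R^m$. Reversing time, we get $\bar T'_x$, $\T'$, and a space $\gt'$ of symmetric maps $\R^m\to\R^{m*}$. The flip exchanges $\T$ and $\T'$. We extend the elements of $\gt$ and $\gt'$ by zero to endomorphisms of $\E$.

\begin{lemma}\label{submodule}
Let $D=D^u\oplus D^s\subset\R^m\oplus\R^{m*}$ be invariant under $G$, $\gt$ and $\gt'$. Then the sub-bundle $pD$, $p\in\X$, of $\Hc$ is leafwise smooth.
\end{lemma}

\begin{proof}
Along $W^u(x)$ we trivialize $\Hc=E^u\oplus\V$ smoothly by holonomy. By Lemma \ref{IP} the sub-bundle consists of the vectors $(v+T_x(u)w,\,w)$ with $v\in pD^u$ and $w\in pD^s$. Now $T_x$ is smooth modulo $\T_x$, and $\T_x$ maps $pD^s$ into $pD^u$.
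\end{proof}

\subsection{Outline of the proof of Theorem \ref{main}}
The theorem follows from four propositions, proved in Sections \ref{sec reg}--\ref{sec iso}. The first one is our substitute for the continuity of the amenable reduction.

\begin{proposition}\label{regular}
An invariant leafwise smooth section of a tensor bundle, possibly twisted by a power of $|\det E^u|$, agrees a.e. with a continuous section. An invariant leafwise smooth section of $\mathrm{End}\,\Hc$ agrees a.e. with a $C^\infty$ section.
\end{proposition}

\begin{proposition}\label{product}
If $\mathsf T\in\gt$ and $\mathsf T'\in\gt'$, then $\mathsf T\mathsf T'|\R^m\in\gl$.
\end{proposition}

Thus $\ga=\gt\oplus\gl\oplus\gt'$ is a Lie subalgebra of $\mathfrak{sp}(\E)$ normalized by $G$. By a {\it submodule} we mean an $\ga$-invariant subspace of $\E$. Since $\Id\in\gl$ acts on $\E$ as $J=\Id\oplus(-\Id)$, every submodule splits as $D=D^u\oplus D^s$.

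\begin{proposition}\label{no splitting}
No $G$-invariant submodule other than $0$ and $\E$ is symplectic.
\end{proposition}

We call a submodule $I_0$ {\it elliptic} if $I_0^u$ and $I_0^s$ are both nonzero, each element of $\gt$ maps $I_0^s$ either to $0$ or onto $I_0^u$, and each element of $\gt'$ maps $I_0^u$ either to $0$ or onto $I_0^s$.

\begin{proposition}\label{no isotropic}
An isotropic $G$-invariant submodule contains no elliptic submodule.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Only the ``only if'' part needs proof. Passing to a finite cover of $M$ can only decrease $G$, and we choose a cover for which $G$ is minimal.

Let $I_0$ be an irreducible submodule. If $0\ne V\subset I_0^u$ is $\gl$-invariant, then $V\oplus\gt'V$ is a submodule by Proposition \ref{product}. So $I_0^u$, and likewise $I_0^s$, is either zero or $\gl$-irreducible.

We claim that $I_0$ is elliptic if both parts are nonzero. The image of $\ga$ in $\mathrm{End}\,I_0$ is reductive, so the trace form is nondegenerate on its derived algebra. This algebra contains $\mathsf T=\frac12[J,\mathsf T]$ for each $\mathsf T\in\gt$. Hence if $\mathsf T|I_0\neq0$, then by the grading there is $\mathsf T'\in\gt'$ with $\mathrm{tr}(\mathsf T\mathsf T'|I_0^u)\ne0$. As $\mathsf T\mathsf T'\in\gl$, it acts on $I_0^u$ as the sum of a nonzero scalar and a skew-symmetric map, so it is invertible there. Thus $\mathsf T I_0^s=I_0^u$. The same argument applies to $\gt'$, which proves the claim.

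Next we show that the module $\E$ is semisimple. Let $\mathbb S$ be the sum of all irreducible submodules, and suppose $\mathbb S\ne\E$. The symplectic complement $\mathbb S^\perp$ then contains an irreducible submodule $I_1$. It lies in the isotropic $G$-invariant submodule $\mathbb S\cap\mathbb S^\perp$, so by Proposition \ref{no isotropic} one of its parts is zero. Say $I_1\subset\R^m$, so that $\gt'I_1=0$. By the flip symmetry, $\gt$ has a nonzero common kernel in $\R^{m*}$, and we pick an irreducible submodule $I_2$ in it. Then $I_1\oplus I_2$ is elliptic. Its $G$-translates span an isotropic submodule, because those of $I_1$ lie in $\mathbb S^\perp\cap\R^m$ and those of $I_2$ lie in $\mathbb S\cap\R^{m*}$. This contradicts Proposition \ref{no isotropic}.

It follows that $\R^m$ is a sum of $\gl$-irreducible subspaces. On each of them $G^0$ acts conformally, with dilation given by a character $\nu:G^0\to\R_+$. Grouping them by $\nu$, we get a decomposition $\R^m=\bigoplus V_\nu$ whose summands are permuted by $G$. Let $P_\nu$ be its projections.

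The $G$-invariant tensor $\sum P_\nu\otimes P_\nu$ defines an invariant parallel section, which is continuous by Proposition \ref{regular}. This tensor bounds the $P_\nu$ and determines them up to order. So the unordered decomposition of $E^u$ is continuous, and it can be ordered on a finite cover of $\M$. As $m\ge2$, this cover comes from a cover of $M$. By minimality of $G$, each $V_\nu$ is $G$-invariant.

Each irreducible submodule $I_0$ lies in some $V_\nu\oplus V_{\nu'}^*$. If both of its parts are nonzero and $\nu\ne\nu'$, then its $G$-translates span an isotropic submodule, contrary to Proposition \ref{no isotropic}. Hence every $V_\nu\oplus V_\nu^*$ is a submodule. It is symplectic, so by Proposition \ref{no splitting} there is only one character $\nu$.

Thus $G^0$, and hence $G$, preserves a conformal structure on $\R^m$. The corresponding invariant conformal structure on $E^u$, normalized by the determinant, is continuous by Proposition \ref{regular}. So the return map of each periodic orbit is conformal on $E^u$, and \cite[Theorem 1.1]{B1} shows that the curvature is constant.
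\end{proof}

\section{Proof of Proposition \ref{regular}}\label{sec reg}

Let $\sigma$ be the section, and let $\sigma^u$ and $\sigma^s$ be its smooth versions on unstable and stable leaves. Let $N_k(x)$ be the $C^k$ norm of $\sigma^u$ on $W^u_1(x)$. The cocycle grows at most like $e^{Ct}$, while the $k$th derivative gains a factor $C_ke^{-k\lambda t}$. So for each large $k$ there is $t>0$ such that
$$
N_k(g^tx)\le\tfrac14N_k(x)+C_1N_{k-1}(x).
$$
By interpolation, there are $\eta>0$ and $C_2$ such that for every $\eta$-dense subset $S$ of $W^u_1(x)$,
$$
C_1N_{k-1}(x)\le\tfrac14N_k(x)+C_2\sup\nolimits_S|\sigma^u|.
$$

By compactness, we can choose finitely many weak stable discs whose union meets every $W^u_1(x)$ in an $\eta$-dense set. We choose them typical, so that $\sigma^s$ is smooth on them and $\sigma^u=\sigma^s$ a.e. on them. Then $\sigma^s$ is bounded on their union. By absolute continuity, for a.e. $x$ we have $\sigma^u=\sigma^s$ at all points where $W^u_1(x)$ meets the discs. Hence $N_k\circ g^t\le\frac12N_k+C_3$ a.e., and recurrence gives $N_k\le2C_3$ a.e.

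The same holds along stable leaves. Thus $\sigma$ has a uniform modulus of continuity along almost every stable leaf, unstable leaf and orbit. By the local product structure it agrees a.e. with a continuous section, and the $C^k$ bounds pass to all leaves by continuity. Finally, a function that is uniformly $C^\infty$ along two transverse continuous foliations with uniformly smooth leaves is $C^\infty$ \cite{J}. Applying this to $W^{cu}$ and $W^s$ gives the second statement. \qed

\section{Proof of Proposition \ref{product}}\label{sec prod}

Fix a typical point $x$ and a small smooth transversal $\Sigma$ to the flow that contains the local leaves $W^u(x)$ and $W^s(x)$. Choose coordinates $(u,s)\in E^u_x\times E^s_x$ on $\Sigma$ that restrict to $\exp^u_x$ and $\exp^s_x$ on the axes. We identify $T\Sigma$ with $\Hc$ along $X$.

The weak foliations cut $\Sigma$ into stable leaves $\W^s_u\ni(u,0)$ and unstable leaves $\W^u_s\ni(0,s)$. We write $[u,s]=\W^s_u\cap\W^u_s$ and denote by $B_\rho$ the ball of radius $\rho$ about the origin. In this section $\e>0$ is arbitrarily small and may change from line to line.

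\subsection{Journ\'e's lemma at a point}
The next lemma follows the method of \cite{J} and of its extension to Cantor sets in \cite{Ll}, but it allows an error term.

\begin{lemma}\label{journe}
Let $A\subset E^u_x$ and $A'\subset E^s_x$ have density one at $0$, and let $k<\beta<k+1$ with $k\in\mathbb N$. Let $\varphi^u$ have bounded $C^{k+1}$ norms on the leaves $\W^u_s$, $s\in A'$, and let $\varphi^s$ have bounded $C^{k+1}$ norms on the leaves $\W^s_u$, $u\in A$. Suppose that $\varphi^u-\varphi^s=O(|(u,s)|^\beta)$ at $[u,s]$ for a.e. $(u,s)\in A\times A'$. Then there is a polynomial $\Pi$ such that $\varphi^u-\Pi$ and $\varphi^s-\Pi$ are $O(\rho^\beta)$ in $B_\rho$ on almost all of these leaves.
\end{lemma}

\begin{proof}
Fix a finite set $S$ in the unit ball of $\R^m$ on which interpolation by polynomials of degree at most $k$ is uniquely solvable. For small dyadic $\rho$ choose generic points $u_i\in A$ and $s_j\in A'$ within $o(\rho)$ of the points of $\rho S$. After rescaling by $1/\rho$, the grid $[u_i,s_j]$ converges to $S\times S$ and the leaves converge smoothly to coordinate planes.

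Let $\Pi_\rho$ be the polynomial of degree at most $k$ in each of $u$ and $s$ that interpolates $\varphi^u$ on the grid. Write $\Pi_\rho=L_\rho+Q_\rho$, where $L_\rho$ consists of the terms of total degree at most $k$. For a polynomial with coefficients $a_\nu$ let $|\cdot|_\rho=\sum|a_\nu|\rho^{|\nu|}$. Along any leaf in $B_{C\rho}$, the derivative of $\Pi_\rho$ of order $k+1$ is $O(\rho^{-k-1}E_\rho)$, where
$$
E_\rho=\rho^\beta+\rho^{k+1}|L_\rho|_1+o(1)\,|Q_\rho|_\rho .
$$

Interpolating along the leaves $\W^u_{s_j}$, we get $\varphi^u-\Pi_\rho=O(E_\rho)$ on them. By the hypothesis and interpolation at the points $[u,s_j]$, we then get $\varphi^s-\Pi_\rho=O(E_\rho)$ on $\W^s_u$ for a.e. $u\in A$. In the same way, $\varphi^u-\Pi_\rho=O(E_\rho)$ on $\W^u_s$ for a.e. $s\in A'$. All these estimates hold in $B_{C\rho}$. In particular, $|\Pi_{\rho/2}-\Pi_\rho|_\rho=O(E_\rho)$. For $q_\rho=\rho^{-\beta}|Q_\rho|_\rho$ and $l_\rho=|L_\rho|_1$ this yields
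$$
q_{\rho/2}\le(2^{\beta-k-1}+o(1))\,q_\rho+C(1+l_\rho),\qquad
l_{\rho/2}\le l_\rho+C\rho^{\beta-k}(1+q_\rho+l_\rho).
$$
Hence both sequences are bounded and $E_\rho=O(\rho^\beta)$. So $L_\rho$ converges to a polynomial $\Pi$, and $|\Pi_\rho-\Pi|_\rho=O(\rho^\beta)$.
\end{proof}

\subsection{Expansion of the stable bundle}
We write $\W^s_u$ as the graph of
$$
s\mapsto u+T_1(u)s+T_2(u)s^2+T_3(u)s^3+O(|s|^4).
$$

\begin{lemma}\label{pointwise}
For a.e. $x$ there are linear maps $L_i$ such that $T_i(u)=L_iu+O(|u|^{2-\e})$.
\end{lemma}

\begin{proof}
The statement is not affected by smooth changes of coordinates that preserve the axes. So we may use uniformly smooth coordinates of this kind at all points $f^nx$. Let $u_n$ be the orbit of $u$, and let $j_n$ be the triple $(T_1,T_2,T_3)$ at $u_n$. Invariance of the foliation gives
$$
j_n=B_nj_{n+1}+C_nu_{n+1}+O(|u_{n+1}|^2+|j_{n+1}|^2).
$$
Here $B_n$ is block triangular, and its diagonal block for $T_i$ has exponent $-(i+1)\chi$. Hence $\|B_n\cdots B_{n'-1}\|\le e^{-2\chi(n'-n)+o(n')}$.

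Since $u_n$ grows only at the rate $\chi$, the linearized equation has a solution $j_n=\mathsf L_nu_n$ given by a convergent series, with $\|\mathsf L_n\|\le e^{o(n)}$. The remainder $r_n=j_n-\mathsf L_nu_n$ satisfies
$$
r_n=B_nr_{n+1}+O\big(e^{o(n)}(|u_{n+1}|^2+|j_{n+1}|^2)\big).
$$
We follow the orbit up to the time $N$ when $|u_N|$ reaches $1/K^-(f^Nx)\geq e^{-o(N)}$. By \eqref{nf}, $|u_n|=e^{-\chi(N-n)+o(N)}$ for $n\le N$.

Suppose that $|j_n|\le e^{-\beta\chi(N-n)+o(N)}$ with $0<\beta\le1$. Summing the recursion, we get $|r_n|\le e^{-2\beta\chi(N-n)+o(N)}$, so $\beta$ can be replaced by $\min(2\beta,1)$. The jets of stable leaves are H\"older continuous, so we can start with some $\beta>0$. After finitely many steps $\beta=1$, and then $|r_0|\le|u|^{2-o(1)}$.
\end{proof}

Let $R(u)=T_1(u)-L_1u$, and define $L_1'$ and $R'(s)$ by reversing time. The tensor $T_x(u)$ is a smooth function of $(u,T_1(u))$ whose derivative in the second variable is the identity at the origin. Therefore
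\begin{equation}\label{RT}
\bar T_x(u)=R(u)+\text{a polynomial of degree at most }2+O(|u|^{3-\e}).
\end{equation}

Let $\tilde E^s$ and $\tilde E^u$ be the smooth plane fields on $\Sigma$ with slopes $L_1u$ and $L_1's$. We identify them with the coordinate planes. Write $E^s$ as the graph of $\hat T:\tilde E^s\to\tilde E^u$, and $E^u$ as the graph of $\hat T':\tilde E^u\to\tilde E^s$. By Lemma \ref{pointwise}, for $|u|,|s|\le\rho$ we have
$$
[u,s]=\big(u+(L_1u)s,\ s+(L_1's)u\big)+O(\rho^{3-\e}),
$$
and the slope of $E^s$ at this point is $T_1(u)+2(L_2u)s+O(\rho^{3-\e})$. Hence at $[u,s]$,
\begin{equation}\label{hatT}
\hat T=R(u)+Q(u,s)+O(\rho^{3-\e}),\qquad \hat T'=R'(s)+Q'(u,s)+O(\rho^{3-\e}),
\end{equation}
where $Q$ and $Q'$ are bilinear.

\subsection{Comparison of two trivializations}
We can project $E^u$ onto $\tilde E^u$ along $\tilde E^s$ or along $E^s$. The first trivialization is smooth along unstable leaves, and the second one along stable leaves. They differ by the map $\Id-\hat T\hat T'$.

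Let $\varphi^u$ and $\varphi^s$ represent $\ell$ in these two trivializations, in an affine chart of the projective space centered at $\ell(x)$. By Lemma \ref{IP} they are uniformly smooth on the leaves through
$$
A'=\{s:K^-(\exp^s_xs)\le C\}\quad\text{and}\quad A=\{u:K^+(\exp^u_xu)\le C\},
$$
respectively, and they are $O(\rho)$ in $B_\rho$. For large $C$ both sets have density one at $0$. Thus at a.e. $[u,s]$ with $u\in A$, $s\in A'$ and $|u|,|s|\le\rho$,
\begin{equation}\label{mismatch}
\varphi^u-\varphi^s=\Xi(\hat T\hat T')+O(\rho^{5-\e}).
\end{equation}
Here $\Xi$ is the infinitesimal action of $\mathrm{End}\,E^u_x$ at the point $\ell(x)$. Its kernel is $p\,\gl\,p^{-1}$.

The right side of \eqref{mismatch} is $O(\rho^{4-\e})$, so Lemma \ref{journe} gives a polynomial $\Pi$ with $\beta=4-\e$. On a typical leaf $\W^u_s$, the function $\varphi^u-\Pi$ is $O(\rho^{4-\e})$ and has bounded $C^5$ norm. So its first derivative is $O(\rho^{3-\e})$. The first coordinate of $[u,s]$ is $u+O(\rho^2)$. Hence, for fixed $s$, the value $(\varphi^u-\Pi)([u,s])$ is a polynomial in $u$ of degree at most $4$ up to $O(\rho^{5-\e})$. The symmetric statement holds for $\varphi^s-\Pi$.

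A {\it difference} is a functional $\Delta=\sum a_i\delta_{u_i}$ that annihilates polynomials of degree at most $4$. We set $\|\Delta\|=\sum|a_i|$. Let $\Delta$ and $\Delta'$ be differences supported at generic points of $A\cap B_\rho$ and $A'\cap B_\rho$. Applying $\Delta\otimes\Delta'$ to \eqref{mismatch} and using \eqref{hatT}, we obtain
\begin{equation}\label{key}
\Xi(\Delta R\cdot\Delta'R')=O\big(\|\Delta\|\,\|\Delta'\|\,\rho^{5-\e}\big).
\end{equation}

It remains to choose the differences. By duality, $\T_y$ is spanned by the values $\Delta\bar T_y$. As $\bar T_y$ is continuous, there is an open set of tuples $(u_i)$ such that the differences supported on each tuple already give all of $\T_y$. So there are a constant $C'$ and a set $\Lambda$ of positive measure with the following property. For $y\in\Lambda$ there is a positive measure set of tuples, with $|u_i|\le C'$ and $K^+(\exp^u_yu_i)\le C'$, on each of which every unit vector of $\T_y$ equals $\Delta\bar T_y$ for some $\|\Delta\|\le C'$.

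Fix $\mathsf T\in\T_x$ and a large $n$ with $f^nx\in\Lambda$. Pulling back by \eqref{equiv}, we get a difference $\Delta$ with
$$
\Delta\bar T_x=\mathsf T,\qquad |u_i|\le e^{-\chi n+o(n)},\qquad\|\Delta\|\le e^{2\chi n+o(n)}.
$$
The orbit of $\exp^u_xu_i$ shadows that of $x$ up to time $n$, and $\psi$ is H\"older. Hence $u_i\in A$ if the constant in the definition of $A$ is large enough. Given $\mathsf T'\in\T'_x$, we construct $\Delta'$ in the same way at a time $-n'$. By the ergodic theorem we can take $n'=n+o(n)$.

Now $\rho=e^{-\chi n+o(n)}$ and $\|\Delta\|,\|\Delta'\|\le\rho^{-2-o(1)}$. By \eqref{RT}, $\Delta R\to\mathsf T$ and $\Delta'R'\to\mathsf T'$ as $n\to\infty$. So \eqref{key} gives $\Xi(\mathsf T\mathsf T')=0$. \qed

\section{Proof of Proposition \ref{no splitting}}\label{sec split}

Suppose that $D$ is such a submodule. Then so is $D^\perp$, and we may assume that $0<k=\dim D^u\le m/2$. By Lemma \ref{submodule} and Proposition \ref{regular}, the projection $P$ of $\Hc$ onto $pD$ along $pD^\perp$ is smooth. Its restriction to $E^u$ is a continuous projection of rank $k$.

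On a fiber of $SM\to M$ the bundle $E^u$ is isomorphic to $TS^m$. For even $m$ this has nonzero Euler class, and hence no proper sub-bundles. Therefore $m$ is odd, $m\ge3$, and $k<m/2$.

The smooth invariant form $\omega_D=\omega(P\cdot,\cdot)$, extended by zero on $X$, has rank $2k$. Its differential is invariant and vanishes on $X$, so $d\omega_D=0$ by \eqref{odd}. Since $m\ge3$, the group $H^2(\M,\R)$ is pulled back from $M$, and $\iota$ acts on it trivially. Hence $\Omega=\omega_D-\iota^*\omega_D$ is exact, $\Omega=d\vartheta$.

By ergodicity, $\Omega^j\wedge\omega^{m-j}=a_j\,\omega^m$ with constants $a_j$. As $\iota^*\omega=-\omega$, we have $a_0=1$ and $a_1=2k/m$. As the rank of $\Omega$ is at most $4k<2m$, we have $a_m=0$. On the other hand, for $j<m$ Stokes' theorem gives
$$
a_{j+1}\int\alpha\wedge\omega^m=\int\alpha\wedge d\vartheta\wedge\Omega^j\wedge\omega^{m-j-1}
=a_j\int\vartheta\wedge\omega^m.
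$$
So $a_m=a_1^m\ne0$, a contradiction. \qed

\section{Proof of Proposition \ref{no isotropic}}\label{sec iso}

Suppose that $I$ is an isotropic $G$-invariant submodule and $I_0\subset I$ is elliptic. We denote by $\I=\I^u\oplus\I^s$ the sub-bundle $pI$ and fix nonzero vectors $a\in I_0^u$ and $b\in I_0^s$. For a frame $p\in\X$ at $x$ we write
$$
v=pa,\quad w=pb,\quad \gamma^u(t)=\exp^u_x(tv),\quad\gamma^s(\tau)=\exp^s_x(\tau w).
$$
We will show that these two lines span closed $su$-quadrilaterals of arbitrary size, which is impossible in negative curvature.

\subsection{Two flows on frames}
Let $\phi^u_tp$ and $\phi^s_\tau p$ be the parallel transports of $p$ along $\gamma^u$ and $\gamma^s$. We put $w(t)=(\phi^u_tp)\,b$ and $v(\tau)=(\phi^s_\tau p)\,a$. Let $\hat\mu$ be the $\sigma$-finite measure on $\X$ obtained from $\mu$ and the left Haar measure of $G$. Holonomies preserve the measures on the fibers, and translations preserve the conditional measures of $\mu$. Hence both flows preserve $\hat\mu$.

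\begin{lemma}\label{zoom}
Let $\mu(\Lambda)>0$ and $R>0$. For a.e. $p$ there is a sequence $n\to\infty$ along which $f^{-n}x\in\Lambda$ and the measure of $\{t\in[-R,R]:f^{-n}\gamma^u(t)\notin\Lambda\}$ tends to $0$.
\end{lemma}

\begin{proof}
Let $\mathcal Y\subset\X$ have finite measure. The image of $\hat\mu|\mathcal Y$ under $\pi\circ\phi^u_t$ is absolutely continuous with respect to $\mu$. Approximating $1_\Lambda$ by continuous functions, we see that $1_\Lambda(f^{-n}\gamma^u(t))-1_\Lambda(f^{-n}x)\to0$ in measure on $\mathcal Y\times[-R,R]$. Pass to a subsequence that converges a.e. By mixing, a.e. $x$ has $f^{-n}x\in\Lambda$ for infinitely many $n$ in this subsequence.
\end{proof}

\subsection{A flat connection on $\I$}\label{connection}
A measurable function is {\it Lusin smooth} if for every $k$ it agrees with a $C^k$ function outside a set of arbitrarily small measure. This holds if the function has approximate Taylor polynomials of all orders at a.e. point \cite{LT}. Approximate derivatives of Lusin smooth functions are Lusin smooth and obey the usual rules of calculus. In particular, identities that hold a.e. can be differentiated.

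The bundle $\I$ is leafwise smooth by Lemma \ref{submodule}. At a.e. $x$, Lemma \ref{journe} applies to the orthogonal projection onto $\I$ with arbitrarily large $\beta$. By absolute continuity, the points $[u,s]$ with $u\in A$ and $s\in A'$ have density one at $x$. So $\I$ is Lusin smooth.

The Frobenius tensor of $\I^\perp\oplus\R X$ is invariant, and hence vanishes by \eqref{odd}. Sections of $\I$ correspond under $\omega$ to $1$-forms that annihilate $\I^\perp\oplus\R X$. As $\I\subset\I^\perp$, for Lusin smooth sections $Y,Z$ of $\I$ we can define $\nabla_YZ\in\I$ by
$$
i_{\nabla_YZ}\,\omega=\mathcal L_Y(i_Z\omega).
$$
This is the Bott connection, as in Weinstein's construction for Lagrangian foliations \cite{W}. Since $d\omega=0$ and $\omega(Y,Z)=0$, we have $[Y,Z]=\nabla_YZ-\nabla_ZY$, and $\nabla$ is flat. Hence for a smooth function $\varphi$ the iterated covariant derivative $\nabla^k\varphi$ is a symmetric $k$-linear form on $\I$. We regard $\nabla^k$ as an invariant Lusin smooth map from $S^k\I$ to the bundle $\D^k$ of differential operators of order at most $k$ on $\M$.

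Extend a vector of $\I_x$ along $W^u(x)$ by holonomy. The extension is differentiable at a.e. $x$ by Lemma \ref{pointwise}. Its covariant derivative in the directions of $\I^u$ defines an invariant tensor, which vanishes by \eqref{odd}. So for a.e. $p$ and a.e. $t$,
\begin{equation}\label{parallel}
\nabla_{\dot\gamma^u}\dot\gamma^u=0,\qquad\nabla_{\dot\gamma^u}w(t)=0.
\end{equation}

\subsection{Jets of stable lines along an unstable line}
By itself, \eqref{parallel} does not prevent $w(t)$ from having a singular part, like a Cantor function. Ellipticity is used to exclude this.

\begin{lemma}\label{tilt}
For a.e. $p$ the function $t\mapsto\bar T_x(tv)w$ is a polynomial of degree at most $2$. In particular, $w(t)$ is smooth.
\end{lemma}

\begin{proof}
First we show that for any $w'\in E^s_x$ the vector field $u\mapsto T_x(u)w'$ has continuous distributional divergence. We view $w'$ as the differential of an affine function $l$ on $W^u(x)$. We have $E^s-\V=\sum_{n\ge0}f^{-n}_*B$, where $B=f^{-1}_*\V-\V$ is uniformly smooth along unstable leaves. The $n$th term, applied to $w'$, is the pull-back of the vector field $B\,d(l\circ f^{-n})$. Divergence with respect to the conditional measures is preserved by $f$, and these measures have uniformly smooth densities. The first two derivatives of $l\circ f^{-n}$ decay exponentially. So the series of divergences converges locally uniformly.

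Write $\bar T_x=P+\mathsf N$, where $P$ is a polynomial and $\mathsf N$ takes values in $\T_x$. For $w'\in pI_0^s$ the vector field $\mathsf Nw'$ is tangent to the planes parallel to $pI_0^u$ and has continuous divergence. On each such plane this is a first order system with constant coefficients for $\mathsf N|pI_0^s$. Its symbol at a covector $\zeta\ne0$ is $\mathsf T\mapsto\zeta\circ\mathsf T$. This is injective, since the nonzero maps $\mathsf T:I_0^s\to I_0^u$ are onto. By elliptic regularity $\mathsf N|pI_0^s$ belongs to $W^{1,2}_{\rm loc}$ on each plane. Hence $t\mapsto\bar T_x(tv)w$ is absolutely continuous for a.e. $p$. Let $e(t)$ be its derivative.

The section $\tilde w(t)=w(t)-\mathsf N(tv)w$ of $\I$ is smooth, and by Section \ref{connection} we have $\frac d{dt}\mathsf N(tv)w=-\nabla_{\dot\gamma^u}\tilde w$ a.e. Choose a set $\Lambda$ of positive measure on which the coefficients of $\nabla$ agree with $C^2$ functions and on which $K^-$ and the local $C^3$ norms of $P$ and $\bar T-T$ are bounded.

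Let $e_n,v_n,w_n$ be the objects associated with $Df^{-n}p$, and suppose $f^{-n}x\in\Lambda$. On the set where $f^{-n}\gamma^u(t)\in\Lambda$, the function $e_n$ agrees with a function whose second derivative is $O(|v_n|^3|w_n|)$. By \eqref{equiv}, $e-Df^ne_n$ is affine, and $\|Df^n\||v_n|^3|w_n|=e^{-\chi n+o(n)}$. By Lemma \ref{zoom}, on each bounded interval $e$ is a limit in measure of affine functions. So $e$ is affine.
\end{proof}

Let $c_j(t)\in\D^j$ be the $j$-jet of the stable line through $\gamma^u(t)$:
$$
c_j(t)\varphi=\frac{d^j}{d\tau^j}\,\varphi\big(\exp^s_{\gamma^u(t)}(\tau w(t))\big)\Big|_{\tau=0}.
$$
We define $d_i(\tau)\in\D^i$ symmetrically. By the stable version of \eqref{parallel}, $c_j(t)=\nabla^j(w(t),\dots,w(t))$ a.e.

From now on we allow $v$ and $w$ to be multiplied by positive numbers, which only rescales $t$ and $\tau$. For a function on $[0,1]$ we denote by $\|\cdot\|_k$ the supremum of its $k$th derivative, computed in a fixed finite atlas.

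\begin{lemma}\label{jets}
For a.e. $p$ the functions $c_j$ and $d_i$ agree a.e., and at $0$, with smooth functions. For all smooth $\varphi$ these satisfy
\begin{equation}\label{mixed}
\frac{d^i}{dt^i}\,c_j(t)\varphi\,\Big|_{t=0}=\frac{d^j}{d\tau^j}\,d_i(\tau)\varphi\,\Big|_{\tau=0}.
\end{equation}
If $\delta=K^-(x)|v|$ is small enough, then $\|c_j\|_k\le C_{j,k}\,\delta^{k-k_0}\|c_j\|_0$ for all $k$, where $k_0$ depends only on $j$.
\end{lemma}

\begin{proof}
Let $\delta$ be small and let $\gamma_n=f^{-n}\gamma^u$. By \eqref{nf}, the $k$th derivatives of $\gamma_n$ and of the holonomy along it are $O(\delta_n^k)$, where $\delta_n=C\delta e^{-\lambda n/2}$.

The filtration of $\D^j$ by order, refined using $E^u\subset E^u\oplus\R X$, is invariant and uniformly smooth along unstable leaves. Its quotients are products of symmetric powers of $E^u$ and $E^s$. We split the filtration orthogonally and trivialize the quotients along $\gamma_n$ by holonomy. The components $e_n^1,e_n^2,\dots$ of $f^{-n}_*c_j$ then satisfy
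$$
e^i_n=A^i_n\,e^i_{n+1}+q^i_n,\qquad q^i_n=\sum_{i'<i}B^{ii'}_n(t)\,e^{i'}_{n+1}.
$$
Here $A_n^i$ does not depend on $t$, the maps $(A^i_n)^{\pm1}$ are bounded, and $\|B_n^{ii'}\|_k\le C_k\delta_n^k$.

Put $S_i=\max_{i'\le i}\|e^{i'}_0\|_0$. We prove by induction on $i$ that $e^i_n$ is smooth and that for some $\kappa_i$ and $k_i$,
\begin{equation}\label{induct}
\|e^i_n\|_k\le C_k\,e^{\kappa_in}\,\delta_n^{k-k_i}S_i\qquad\text{for all }k,n\ge0.
\end{equation}
By the inductive assumption, $q_n^i$ satisfies this estimate with $i-1$ in place of $i$ on the right. So for all sufficiently large $k$ the $k$th derivative of the sum in
$$
e^i_0=A^i_0\cdots A^i_{N-1}\,e^i_N+\sum_{n<N}A^i_0\cdots A^i_{n-1}\,q^i_n
$$
converges uniformly as $N\to\infty$.

To treat the first term, take $\Lambda$ as in the previous proof, with $C^k$ bounds and with $\nabla^j$ of class $C^k$ on it. Let $N$ run through the sequence of Lemma \ref{zoom}. By Lemma \ref{tilt}, the $l$th derivative of $Df^{-N}w(t)$ is $O(|w_N||v_N|^{l-2})$ for $l\le k$. Hence, outside a set of measure $o(1)$, $e^i_N$ agrees with a function whose $k$th derivative is $O(|w_N|^j|v_N|^{k-2j})$. For large $k$ this tends to zero even after multiplication by $A_0^i\cdots A_{N-1}^i$.

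It follows that $e_0^i$ is a.e. the sum of a polynomial of degree less than $k$ and a $k$-fold primitive of the differentiated series. So $e_n^i$ is smooth, and its $k$th derivative is
$$
\sum_{n'\ge n}A^i_n\cdots A^i_{n'-1}\,(q^i_{n'})^{(k)}.
$$
This gives \eqref{induct} for large $k$. For the remaining $k$ we interpolate with the bound $\|e_n^i\|_0\le Ce^{Cn}S_i$, which follows from invertibility of the cocycle. The induction is complete, and $n=0$ gives the stated estimate.

Smoothness on the whole line follows by equivariance, and agreement at $0$ for a.e. $p$ follows from invariance of $\hat\mu$. Finally, the derivative of a smooth function equals its approximate derivative. So by \eqref{parallel}, both sides of \eqref{mixed} equal $\nabla^{i+j}\varphi$ evaluated on $i$ copies of $v$ and $j$ copies of $w$.
\end{proof}

We call a frame {\it typical} if Lemma \ref{jets} holds for it and for all its iterates under $Df$.

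\subsection{Estimates at small scales}
Let $h$ be a small parameter. Implied constants may depend on the orders of derivatives and on the exponents involved, but not on $h$ or on the frame. A function on $[0,1]$ is {\it $\theta$-flat} if $\|\cdot\|_k=O(h^{\theta k})$ for each $k\ge1$.

\begin{lemma}\label{flat}
For any $r,\e>0$ there are $\theta>0$ and numbers $r_j$ with the following property. If $K^-(x)\le h^{-r}$ and $\gamma^u([0,1])\subset W^u_{h^\e}(x)$, then $\gamma^u$ is $\theta$-flat. If, in addition, $p$ is typical, then
\begin{equation}\label{cflat}
\|c_j\|_k=O(h^{\theta k-r_j})\,\|c_j\|_0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{hol}, $|v|\le h^{-Cr}$. So for some $n=O(\log(1/h))$ the frame $Df^{-n}p$ has $\delta\le h$. For this frame the assertions hold with $\theta=1$, by \eqref{nf} and Lemma \ref{jets}.

We return to time $0$ in a bounded number of steps $F=f^{n'}$ with $e^{\kappa n'}\le h^{-\e/2}$, so that $\|D^lF\|=O(h^{-\e l/2})$. All intermediate curves have diameter $O(h^\e)$. If such a curve is $\theta$-flat, then by interpolation its $k$th derivative is $O(h^{\e/2+\theta k/2})$. By the chain rule, its image under $F$ is $\theta/2$-flat.

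Similarly, the matrix by which $F$ acts on $\D^j$ along the curve has $k$th derivative $O(h^{\theta k/2-C_j})$, and its inverse is $O(h^{-C_j})$. So \eqref{cflat} persists, with $\theta/2$ in place of $\theta$ and a larger $r_j$.
\end{proof}

We note two consequences. First, by \eqref{cflat} with large $k$, the function $c_j$ is a polynomial of bounded degree up to an error $o(1)\|c_j\|_0$. By the Remez inequality, for any $E\subset[0,1]$ of measure at least $1/2$ and any $k$,
\begin{equation}\label{remez}
\|c_j\|_k=O\big(\sup\nolimits_E|c_j|\big).
\end{equation}

Second, the assumption on the size of $\gamma^u$ can be checked on Taylor coefficients:
\begin{equation}\label{exit}
\begin{gathered}
\text{if $K^-(x)\le h^{-r}$, $\theta N\ge2\e$, and the derivatives of $\gamma^u$ at $0$}\\
\text{of orders $1,\dots,N$ are $O(h^{2\e})$, then $\gamma^u$ is $\theta$-flat.}
\end{gathered}
\end{equation}
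Indeed, apply Lemma \ref{flat} on the maximal initial interval on which the curve stays in $W^u_{h^\e}(x)$. By Taylor's formula the curve moves only $O(h^{2\e})$ on this interval, so the interval is all of $[0,1]$.

\subsection{A Hartogs type lemma}
The next lemma turns the formal identity \eqref{mixed} into an estimate on a rectangle whose size does not depend on the bound for $K^\pm$. Let $\tilde\gamma(t)=\pi(\phi^u_t\phi^s_1p)$ be the unstable line issuing from $\gamma^s(1)$.

\begin{lemma}\label{hartogs}
Fix $r,\e,N_0>0$. Let $p$ be typical, with $d_i$ agreeing with their smooth versions at $\tau=1$. Suppose that
\begin{enumerate}
\item $\gamma^u([0,1])\subset W^u_{h^{3\e}}(x)$ and $\gamma^s([0,1])\subset W^s_{h^{3\e}}(x)$;
\item $K^-(x)$, $K^+(x)$ and $K^-(\gamma^s(1))$ are at most $h^{-r}$;
\item $K^+(\gamma^u(t))\le h^{-r}$ for $t$ in a set $E\subset[0,1]$ of measure at least $1/2$.
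\end{enumerate}
If $h$ is small enough, then for every $t\in[0,1]$ the point $\tilde\gamma(t)$ is within $O(h^{N_0})$ of $W^s_1(\gamma^u(t))$.
\end{lemma}

\begin{proof}
Take $\theta$ from Lemma \ref{flat} and fix $N$ with $\theta N\ge\max(N_0,3\e)$. We work in a chart centered at $x$. Let $y_j(t)$ and $z_i(\tau)$ be obtained by applying $c_j(t)/j!$ and $d_i(\tau)/i!$ to the coordinate functions. These are the Taylor coefficients of the stable and unstable lines. The components of $c_j$ are polynomials in $y_1,\dots,y_j$, homogeneous of weight $j$ if $y_l$ has weight $l$, and similarly for $d_i$.

Let $\sigma\in(0,1]$ be the largest number such that $\sigma^j\|y_j\|_0\le h^{2\e}$ for $1\le j\le N$. We replace $w$ by $\sigma w$, and we will show below that in fact $\sigma=1$. Set
$$
\Psi(t,\tau)=\sum_{j\le N}y_j(t)\,\tau^j,\qquad t,\tau\in[0,1].
$$

For a.e. $t\in E$ the stable line through $\gamma^u(t)$ is $\theta$-flat by \eqref{exit}. So on $E$ we have $c_j=O(h^{\theta j})$ for each $j$, and $c_j=O(h^{2\e})$ for $1\le j\le N$. By \eqref{remez}, for each $k$,
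\begin{equation}\label{ybound}
\|y_j\|_k=O(h^{\theta j})\ \text{ for each }j,\qquad\|y_j\|_k=O(h^{2\e})\ \text{ for }j\le N.
\end{equation}
Thus $\Psi(t,\cdot)$ is $\theta$-flat. By \eqref{cflat} and \eqref{ybound}, $\Psi(\cdot,\tau)$ is $\theta'$-flat for some $\theta'>0$ depending on $N$.

For a.e. $t$ the curve $\Psi(t,\cdot)$ has contact of order $N$ with $W^s(\gamma^u(t))$ at $\tau=0$. We compose it with uniformly smooth defining functions of this leaf and apply Taylor's formula. By continuity we get, for all $t$ and $\tau$,
\begin{equation}\label{near s}
\mathrm{dist}\big(\Psi(t,\tau),W^s_1(\gamma^u(t))\big)=O(h^{\theta N}).
\end{equation}

By \eqref{mixed}, $z_i^{(j)}(0)/j!=y_j^{(i)}(0)/i!$, and this is $O(h^{\theta j})$. In particular, each derivative of $d_i$ at $0$ is bounded. The stable version of \eqref{cflat} and Taylor's formula then give $\|d_i\|_0=O(1)$, and hence $\|z_i\|_k=O(h^{\theta k-r_i})$. Using Taylor's formula once more, with $k$ large, we obtain for each $i$
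\begin{equation}\label{coeff}
z_i(\tau)=\frac1{i!}\,\partial_t^i\Psi(0,\tau)+O(h^{\theta N}).
\end{equation}

For a.e. $\tau$, the $z_i(\tau)$ are the Taylor coefficients of a curve in $W^u(\gamma^s(\tau))$. Compose $\Psi(\cdot,\tau)$ with defining functions of this leaf. By \eqref{coeff}, each Taylor coefficient of the composition at $0$ is $O(h^{\theta N})$. By $\theta'$-flatness, so is each derivative of sufficiently high order on $[0,1]$. Hence
\begin{equation}\label{near u}
\mathrm{dist}\big(\Psi(t,\tau),W^u_1(\gamma^s(\tau))\big)=O(h^{\theta N}).
\end{equation}

The angle between $E^u$ and $E^s$ is bounded below. So \eqref{near s}, \eqref{near u} and assumption (1) give $\Psi=O(h^{3\e})$. Then $\|y_j\|_0=O(h^{3\e})$ for $j\le N$. For small $h$ this contradicts the maximality of $\sigma$, unless $\sigma=1$.

The Taylor coefficients of $\tilde\gamma$ are therefore $z_i(1)$. They are $O(h^{2\e})$ by \eqref{ybound} and \eqref{coeff}, so $\tilde\gamma$ is $\theta$-flat by \eqref{exit}. Now \eqref{coeff} and flatness of both curves give $\tilde\gamma-\Psi(\cdot,1)=O(h^{\theta N})$, and \eqref{near s} completes the proof.
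\end{proof}

\subsection{Closed quadrilaterals}
We lift the lines to the unit tangent bundle of the universal cover. Let $\xi(t)$ be the forward endpoint of $\gamma^u(t)$, and let $\eta(\tau)$ be the backward endpoint of $\gamma^s(\tau)$.

\begin{lemma}\label{closed}
The following holds for a.e. $p$ and every rational $t_0>0$. If $\xi([0,t_0])$ and $\eta([0,1])$ are disjoint, then $W^s(\gamma^u(t))$ meets $W^u(\gamma^s(\tau))$ for all $t\in[0,t_0]$ and $\tau\in[0,1]$.
\end{lemma}

\begin{proof}
We call a frame $q$ {\it good} if $K^-(\pi q)\le h^{-r}$ and $K^+(\pi\phi^u_tq)\le h^{-r}$ for at least half of the $t\in[0,t_0]$. Let $|q|=\max(\|q\|,\|q^{-1}\|)$. We claim that, for large $r$ and fixed $R$, the frames with $|q|\le R$ that are not good have measure $O(h^3)$.

In each fiber of $\X$ the set $\{|q|\le R'\}$ has measure at most a fixed power of $R'\ge2$. By \eqref{tail} we may discard the frames with $K^->h^{-r_1}$, where $cr_1=3$. For the remaining ones, $|\phi^u_tq|=O(h^{-Cr_1})$ on $[0,t_0]$ by \eqref{hol}. By \eqref{tail} and invariance of $\hat\mu$, those that are not good have measure $O(h^{cr-C'r_1})$. This proves the claim.

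By invariance of $\hat\mu$ under $\phi^s$ and the Borel--Cantelli lemma, for a.e. $p$ and all small dyadic $h$ the frame $p$ is good, and $\phi^s_\tau p$ is good for $\tau\in[0,1]$ outside a set of measure less than $h$. So we can choose a $2h$-dense sequence $0=\tau_0<\tau_1<\cdots$ in $[0,1]$, with $O(1/h)$ terms, such that the frames $p_i=\phi^s_{\tau_i}p$ are good and generic on this orbit. Let $\gamma_i(t)=\pi(\phi^u_tp_i)$.

Consider the vectors in the leaves $W^u(\gamma^s(\tau))$, $\tau\in[0,1]$, whose forward endpoints lie in a small closed neighborhood of $\xi([0,t_0])$. By the disjointness assumption they form a compact set $\mathcal K$.

Suppose that $\gamma_i([0,t_0])\subset\mathcal K$. We multiply the two vectors of $p_i$ by $t_0$ and $\tau_{i+1}-\tau_i$, and apply $f^{-n}$ with $e^{\kappa n}\approx h^{-1/2}$. The unstable side then has size $O(h^{\lambda/2\kappa})$, and the stable side has size $O(h^{1/2})$. The functions $K^\pm$ change by at most a fixed power of $h$, and $K^+$ is bounded on $\gamma^s([0,1])$. So Lemma \ref{hartogs} applies, with $\e=\lambda/12\kappa$ and a larger $r$. Returning by $f^n$, we see that for any fixed $N_0$ the point $\gamma_{i+1}(t)$ is within $O(h^{N_0})$ of $W^s_1(\gamma_i(t))$.

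A strong stable leaf is labeled by its forward endpoint and the value of the Busemann function. This label is H\"older on compact sets, say with exponent $\beta$, and we take $N_0>1/\beta$. By induction on $i$, the labels of $\gamma_i(t)$ and $\gamma_0(t)$ differ by $O(h^{\beta N_0-1})$, and in particular all the curves $\gamma_i$ stay in $\mathcal K$. Now let $h\to0$ and $\tau_i\to\tau$. Any limit point of $\gamma_i(t)$ lies in $W^s(\gamma^u(t))\cap W^u(\gamma^s(\tau))$.
\end{proof}

Let $(\cdot\,|\,\cdot)$ be the Gromov product on the boundary at infinity. It is continuous with values in $[0,\infty]$, and it is infinite exactly on the diagonal. Along the geodesic with endpoints $\xi$ and $\eta$, the sum of the two Busemann functions equals $-2(\xi|\eta)$. One of these functions is constant on strong stable leaves, and the other on strong unstable leaves. So the quadrilaterals of Lemma \ref{closed} give
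\begin{equation}\label{gromov}
(\xi(t)|\eta(\tau))=(\xi(t)|\eta(0))+(\xi(0)|\eta(\tau))-(\xi(0)|\eta(0)).
\end{equation}

The right side is finite and continuous on $[0,\infty)\times[0,1]$. Since $\xi(0)\notin\eta([0,1])$, the identity holds for small $t$, and it rules out a first time at which $\xi(t)$ meets $\eta([0,1])$. Hence \eqref{gromov} holds for all $t\ge0$.

As $t\to\infty$, the point $\gamma^u(t)$ leaves every compact part of $W^u(x)$, and so $\xi(t)\to\eta(0)$. For $\tau=1$ the right side of \eqref{gromov} tends to infinity. The left side tends to $(\eta(0)|\eta(1))$, which is finite because $w\ne0$. This contradiction proves Proposition \ref{no isotropic}. \qed

\end{document}
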